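# Planted Colorings Give Near-Quadratic Multi-Pass Streaming Lower Bounds for the Chromatic Number

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the space needed to approximate the chromatic number $\chi(G)$ of an $n$-vertex graph whose edges arrive in a stream that may be read many times.

Abboud, Censor-Hillel, Khoury, and Paz (TALG 2021) showed that computing $\chi(G)$ in $p$ passes requires $\Omega(n^2/p)$ bits, and their construction also rules out approximation ratios below $4/3$. Assadi, Sundaresan, and Yazdanyar (SODA 2026) proved lower bounds for much larger ratios, but only for one pass. These results left open whether a constant-factor approximation is possible with near-linear space and a few passes.

We show that it is not. Every randomized $p$-pass $\alpha$-approximation algorithm needs $n^2/\big(p(\alpha\log n)^{O(1)}\big)$ bits, even when the edges arrive in random order. For every constant or polylogarithmic $\alpha$, this determines the product of space and passes up to polylogarithmic factors. The main step shows that a protocol with little communication has advantage only about $n^{-3/2}$ in detecting one planted independent set of polylogarithmic size. This is small enough to plant an entire coloring, one color class at a time.

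## 1 Introduction

Graph coloring is one of the central problems of combinatorial optimization. A proper $q$-coloring of a graph $G$ partitions its vertices into $q$ independent sets, and the chromatic number $\chi(G)$ is the least $q$ for which such a partition exists.

In the *streaming model*, the edges of $G$ arrive one at a time. An algorithm makes $p$ passes over them using $s$ bits of memory. Its running time is unrestricted, so NP-hardness is no obstacle, and $O(n^2)$ bits always suffice. An algorithm with $s=n\operatorname{polylog} n$ is called *semi-streaming*.

Much of the work on streaming coloring compares the number of colors with an upper bound on $\chi(G)$. Assadi, Chen, and Khanna [ACK19] gave a one-pass semi-streaming algorithm that uses $\Delta+1$ colors, where $\Delta$ is the maximum degree. Bera, Chakrabarti, and Ghosh [BCG20] obtained colorings in terms of degeneracy, and Flin and Halldórsson [FH26] recently studied colorings with $\Delta-1$ colors.

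A second line of work concerns $\chi(G)$ itself. Assadi, Sundaresan, and Yazdanyar [ASY26] showed that distinguishing $\chi(G)\le q$ from $\chi(G)\ge 2^{\Omega(q)}$ needs $n^{2-o(1)}$ bits for small $q$. In random order, they proved an $\Omega(n^2)$ bound for $q$ versus $\Omega(q^2)$ when $q$ is constant. Thoumi [Tho26] later improved some of their adversarial-order bounds. These lower bounds apply to one pass. They use the fact that the algorithm learns too late which edges it should have kept.

Less is known for many passes. Abboud, Censor-Hillel, Khoury, and Paz [ACKP21] proved that $ps=\Omega(n^2)$ for deciding $3$-colorability, and hence for any ratio below $4/3$. Their bounds were developed for the distributed CONGEST model, where they expected that looser approximations are also hard. For the clique and independence numbers, near-quadratic communication bounds for large ratios go back to Halldórsson, Sun, Szegedy, and Wang [HSSW12]. For the chromatic number, we know of no earlier result that excludes a two-pass semi-streaming algorithm with a large constant ratio. This leads to the following question.

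> *Can repeated passes give a constant-factor approximation of the chromatic number in small space?*

We give a negative answer, with a bound that is optimal up to polylogarithmic factors.

### 1.1 Our Results

Our first theorem covers every approximation ratio and every number of passes.

**Theorem 1.1** (Informal Corollary 5.2, approximation). *Every randomized $p$-pass, $s$-bit algorithm that approximates $\chi(G)$ within a factor $\alpha$ satisfies $ps\ge n^2/(\alpha\log n)^{O(1)}$, even on random-order streams.*

In particular, a semi-streaming algorithm with a polylogarithmic ratio needs $n/\operatorname{polylog} n$ passes. For comparison, one can split the vertices into $\lfloor\alpha\rfloor$ nearly equal parts, store the subgraph inside each part, and add up their chromatic numbers. This is a one-pass $\alpha$-approximation with $O(n^2/\alpha+n\log n)$ bits.

The graphs behind Theorem 1.1 have large chromatic number. Our second theorem gives a superlinear bound as soon as the chromatic number is a large enough power of $\alpha\log n$.

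**Theorem 1.2** (Informal Theorem 5.1, gap coloring). *For $(\alpha\log n)^{O(1)}\le q\le n/(\alpha\log^3 n)$, distinguishing $\chi(G)\le q$ from $\chi(G)>\alpha q$ requires $ps\ge nq/(\alpha\log n)^{O(1)}$.*

Both theorems follow from an average-case communication bound.

**Theorem 1.3** (Informal Theorem 4.1, planted coloring). *Let $\ln N\le k\le N^{1/200}$, and divide the vertex pairs of an $N$-vertex graph at random among $k^{54}$ players. With $N^2/k^{60}$ bits of communication, the players cannot distinguish a random graph of density $\Theta(1/\log N)$ from one with up to $N$ planted independent sets of size $k$.*

## 2 Technical overview

We first explain why one planted set must be hidden with very small advantage. We then describe how we obtain that advantage. In this section $k$ is polylogarithmic in $N$.

### 2.1 From one independent set to a coloring

A random graph of density $\theta=\Theta(1/\log N)$ has independence number $O(\log^2N)$, so its chromatic number is $\Omega(N/\log^2 N)$. Deleting all edges inside one random $k$-set raises the independence number to at least $k$. However, it lowers the chromatic number by less than $k$. To gain a large factor we must plant about $(N/k)\log N$ sets, enough to cover every vertex.

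We plant these sets one at a time and use a hybrid argument. This requires advantage well below $1/N$ for each set. The two distributions in each step must therefore be chosen with some care.

**Example 2.1** (Counting edges). One planting removes about $\theta\binom k2$ edges. The number of edges has standard deviation of order $\sqrt\theta N$, and the players can compute it cheaply. This already gives advantage of order $\sqrt\theta k^2/N$, which is too large.

We therefore compare a planting with a *thinning*, which deletes the same expected number of edges at independent positions. The first difference between the two operations involves three vertices and has size about $N^{-3/2}$.

### 2.2 Truncation by matchings

The likelihood ratio of a planted set is a product over its $\binom k2$ pairs. Expanding it gives one term for each graph on the planted set. A natural plan is to bound the terms with few edges by a second moment calculation, and to argue that the protocol knows too little to use the others. The next example shows that the number of edges is the wrong measure.

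**Example 2.2** (Revealed vertices). The players can reveal all edges at a $\delta$ fraction of the vertices, where $\delta=k^{-O(1)}$. The planted set contains such a vertex with probability about $\delta k$, which is far larger than $1/N$. In that case the protocol knows $k-1$ pairs of the planted set.

The known pairs in this example form a star. It is much harder to know many *disjoint* pairs, because their positions are nearly independent. Except with polynomially small probability, the pairs that the transcript noticeably biases can all be covered by $O(\log N)$ vertices of the planted set.

We therefore group terms by their greedy matchings. A term with a small matching has a small vertex cover, and there are few enough such graphs for the second moment calculation to work. A term with a large matching contains many pairs about which the transcript says almost nothing, so it contributes very little.

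### 2.3 Relation to prior work

Rashtchian, Woodruff, Ye, and Zhu [RWYZ21] proved communication lower bounds for detecting one planted clique. Garg, Hastings, Pabbaraju, and Sharan [GHPS26] proved multi-pass memory lower bounds for planted bicliques. These bounds concern constant advantage, which is not enough for our hybrid argument.

Several of our ingredients are known. Random partitions were used for random-order lower bounds by Chakrabarti, Cormode, and McGregor [CCM08]. Bounding the second moment of a truncated likelihood ratio is the basis of the low-degree method [KWB19]. Grouping subgraphs by the output of a greedy procedure is analogous to Penrose's grouping by spanning trees [Pen67]. Our main estimate is one-sided, as in Razborov's corruption argument [Raz92].

The reduction uses the information-theoretic direct sum method [CSWY01, BJKS04]. Our cost measure is a form of Rényi information cost [PP16], and we pass to it by a truncation in the spirit of [JRS03]. We prove the statements we need, apart from standard facts of information theory.

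## 3 Preliminaries

In this section we fix the models and record one basic lemma. Logarithms and information are measured in base $e$. All implicit constants are absolute.

### 3.1 Streams

A $p$-pass algorithm with $s\ge1$ bits of memory has unlimited time and free access to a random string. In a *random-order* stream the edges are permuted uniformly at random, and the same order is used in every pass. On every valid input graph, the algorithm must be correct with probability at least $2/3$ over the order and its random string. Lower bounds in this model also hold for adversarial order. An *$\alpha$-approximation* is a number between $\chi(G)$ and $\alpha\chi(G)$.

### 3.2 Random graphs

Let $G\sim G(N,\theta)$ with $\theta\le1/4$. For a pair $f$ of vertices, define
$$
Z(f)=\frac{\mathbf 1[f\notin G]}{1-\theta}
\qquad\text{and}\qquad
\xi(f)=Z(f)-1=\frac{\theta-\mathbf 1[f\in G]}{1-\theta}.
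$$
The variables $\xi(f)$ are independent and satisfy $|\xi(f)|\le1$. They have mean zero and variance $\sigma=\theta/(1-\theta)$. Thus $\mathbb E Z(f)^2=1+\sigma=1/(1-\theta)$.

Fix an integer $k$, and put $\gamma=\binom k2/\binom N2\le k^2/N^2$. A *planting* chooses a uniform $k$-set and deletes all edges inside it. A *thinning* chooses each pair independently with probability $\gamma$ and deletes the edges on the chosen pairs.

We write $\mathcal Y_q$ for the result of applying $q$ independent plantings to $G(N,\theta)$, and $\mathcal N_q$ for the result of $q$ independent thinnings. Note that $\mathcal N_q=G(N,\theta(1-\gamma)^q)$.

### 3.3 Communication and leakage

A protocol has $t$ players and public coins $R$, which are independent of the input graph. The public coins give every vertex pair an independent, uniformly random *owner* in $[t]$, and they may contain further randomness. Player $j$ sees the restriction $G^j$ of $G$ to the pairs that it owns, and may use private coins.

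The players write a bounded number of symbols on a shared board. The next speaker and the final answer are determined by $R$ and the board. We denote the transcript by $\Pi$. As usual, we may assume that each symbol is drawn afresh from a distribution determined by $R$, the board, and the speaker's input.

For fixed $R$, the probability of a transcript has the form $\Pr[\pi\mid G]=\prod_j g_j(\pi,G^j)$. This gives the following standard fact.

**Observation 3.1.** *If $G\sim G(N,\theta)$, then $G^1,\ldots,G^t$ are independent conditioned on $(R,\Pi)$.*

We say that a protocol has *leakage at most $c$* if, for every value of $R$,
$$
\sum_\pi\max_G\Pr[\pi\mid G]\le e^c .
$$
A protocol that writes at most $c$ bits has leakage at most $c$. The next lemma shows that small leakage leaves most pairs nearly unbiased.

**Lemma 3.2.** *Run a protocol with leakage at most $c$ on $G\sim G(N,\theta)$, and let $J(f)=\mathbb E[\xi(f)\mid R,\Pi]$. With probability at least $1-e^{-c}$, we have $\sum_fJ(f)^2\le2c$.*

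*Proof.* Fix $R$. The transcripts with $\Pr[\pi]<e^{-2c}\max_G\Pr[\pi\mid G]$ have total probability at most $e^{-c}$.

Given any other transcript, the conditional law of $G$ has density at most $e^{2c}$ with respect to $G(N,\theta)$. Its relative entropy is therefore at most $2c$. Relative entropy with respect to a product measure is at least the sum of the relative entropies of the marginals. Pinsker's inequality now gives
$$
\sum_f2\big(\Pr[f\in G\mid\pi]-\theta\big)^2\le2c .
$$
Hence $\sum_fJ(f)^2\le c/(1-\theta)^2\le2c$. ∎

## 4 Planted Colorings

In this section we prove the communication lower bound. Let $N$ be sufficiently large, let $k$ be an integer with $\ln N\le k\le N^{1/200}$, and set
$$
r=\lceil\ln N\rceil,\qquad h=11r,\qquad \theta=\frac1{4h},\qquad t=k^{54},\qquad c=\frac{N^2}{k^{60}}. \tag{1}
$$
By Bernoulli's inequality,
$$
(1-\theta)^{-2h}\le2. \tag{2}
$$

**Theorem 4.1** (Planted coloring). *For every $q\ge1$ and every $t$-player protocol with leakage at most $c$, the acceptance probabilities on $\mathcal Y_q$ and $\mathcal N_q$ differ by $O(qk^3N^{-3/2})$.*

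Most of the work lies in the case of one planted set.

**Lemma 4.2** (One planted set). *Theorem 4.1 holds for $q=1$.*

We first split the likelihood ratio into two parts and prove three estimates about them. The proofs of Lemma 4.2 and Theorem 4.1 come at the end of the section.

### 4.1 Expansion by greedy matchings

Run the protocol on $G\sim G(N,\theta)$, and let $A$ be the indicator that it accepts. Independently of $(R,G,\Pi)$, let $x=(x_1,\ldots,x_k)$ be a uniform tuple of distinct vertices.

Let $K=\binom{[k]}2$. For $e=\{a,b\}\in K$, write $x_e=\{x_a,x_b\}$, $Z_e=Z(x_e)$, and $\xi_e=\xi(x_e)$. For $T\subseteq K$, put $Z_T=\prod_{e\in T}Z_e$ and $\xi_T=\prod_{e\in T}\xi_e$. Every fixed $T$ satisfies
$$
Z_T\ge0\qquad\text{and}\qquad\mathbb E[Z_T\mid R,x]=1. \tag{3}
$$

In $G(N,\theta)$, deleting the edges inside a set has the same effect as conditioning on their absence. The acceptance probabilities on $\mathcal Y_1$ and $\mathcal N_1$ are therefore
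$$
\mathbb E[A\,Z_K]\qquad\text{and}\qquad\mathbb E[A\,\Lambda],
\qquad\text{where }\ \Lambda=\prod_f\big(1+\gamma\xi(f)\big). \tag{4}
$$

Fix a linear order on $K$. The *greedy matching* of $T\subseteq K$ is obtained by scanning $T$ in this order and taking each pair that is disjoint from the pairs already taken. The scan stops once $h$ pairs have been taken.

For a matching $M\subseteq K$ with $|M|\le h$, let $B(M)$ consist of the pairs outside $M$ that meet an earlier pair of $M$. If $|M|=h$, we also put in $B(M)$ all pairs that come after the last pair of $M$.

**Lemma 4.3.** *We have $Z_K=\mathrm{Low}+\mathrm{High}$, where*
$$
\mathrm{Low}=\sum_{|M|<h}\xi_MZ_{B(M)}
\qquad\text{and}\qquad
\mathrm{High}=\sum_{|M|=h}\xi_MZ_{B(M)},
$$
*and both sums range over matchings. Moreover, $\mathrm{Low}$ is the sum of $\xi_T$ over all $T$ whose greedy matching has fewer than $h$ pairs.*

*Proof.* Expanding the product gives $Z_K=\sum_{T\subseteq K}\xi_T$. The greedy matching of $T$ equals $M$ exactly when $M\subseteq T\subseteq M\cup B(M)$. The sum of $\xi_T$ over these sets is $\xi_M\prod_{e\in B(M)}(1+\xi_e)=\xi_MZ_{B(M)}$. ∎

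Each of the two sums has at most $k^{2h}$ terms.

### 4.2 Small matchings

After averaging over $x$, the low part is close to the likelihood ratio of a thinning. This estimate does not involve the protocol.

**Lemma 4.4.** $\ \mathbb E_G\big|\mathbb E_x\mathrm{Low}-\Lambda\big|=O(k^3N^{-3/2})$.

*Proof.* For a set $H$ of pairs from $[N]$, let $\xi(H)=\prod_{f\in H}\xi(f)$, and let $v(H)$ be the number of vertices that $H$ touches. The functions $\xi(H)$ are orthogonal, and $\mathbb E\,\xi(H)^2=\sigma^{|H|}$. We have
$$
\Lambda=\sum_H\gamma^{|H|}\xi(H)
\qquad\text{and}\qquad
\mathbb E_x\mathrm{Low}=\sum_H\lambda_H\,\xi(H).
$$
Here $\lambda_H$ is the probability that $H$ is the image under $x$ of a set $T$ whose greedy matching has fewer than $h$ pairs. Such a greedy matching is maximal in $T$. Hence $\lambda_H=0$ unless $H$ has a vertex cover of size at most $2h$. Also, $0\le\lambda_H\le(k/N)^{v(H)}$.

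We have $\lambda_\varnothing=1$, and $\lambda_H=\gamma$ when $|H|=1$. Thus the two expansions agree on all $H$ with at most one pair.

Every other $H$ has $v=v(H)\ge3$. There are at most $N^v$ choices for its vertex set and at most $2^v$ choices for a cover of size at most $2h$. At most $2hv$ pairs of the vertex set meet the cover. Once both are fixed, the sum of $\sigma^{|H|}$ is therefore at most $(1+\sigma)^{2hv}\le2^v$, by (2). It follows that
$$
\sum_{|H|\ge2}\lambda_H^2\,\sigma^{|H|}\le\sum_{v\ge3}\Big(\frac{4k^2}N\Big)^v=O(k^6/N^3).
$$
For the other expansion,
$$
\sum_{|H|\ge2}\gamma^{2|H|}\sigma^{|H|}\le\sum_{i\ge2}(N^2\gamma^2)^i=O(k^8/N^4)=O(k^6/N^3).
$$
The triangle inequality bounds the $L^2$ distance by $O(k^3N^{-3/2})$, and the $L^1$ distance is no larger. ∎

### 4.3 Large matchings

We now use the protocol. Call a pair $e\in K$ *biased* if $|J(x_e)|>k^{-4}$, with $J$ as in Lemma 3.2. Call it *shared* if $x_e$ has the same owner as $x_{e'}$ for some other $e'\in K$.

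We say that $(R,\Pi,x)$ is *good* if neither the biased pairs nor the shared pairs contain a matching of size $r$. Otherwise it is *bad*.

**Lemma 4.5.** $\ \big|\mathbb E[A\cdot\mathbf 1_{\rm good}\cdot\mathrm{High}]\big|\le N^{-2}$.

*Proof.* Condition on a good value of $(R,\Pi,x)$. This determines $A$. Take one maximal matching of biased pairs and one of shared pairs, and let $W\subseteq[k]$ be the set of their endpoints. Then $|W|<4r$, and $W$ meets every biased or shared pair. Call a pair *free* if it is disjoint from $W$.

The owner of a free pair owns no other pair inside $x$. By Observation 3.1, the variables $Z_e$ of the free pairs are conditionally independent of each other and of the vector of all remaining $Z_e$. A free pair is also not biased, so the conditional mean of $\xi_e$ has absolute value at most $k^{-4}$.

Fix a matching $M$ of size $h$. At least $h-4r$ of its pairs are free, and each contributes a factor of absolute value at most $k^{-4}$. For its other pairs we use $|\xi_e|\le1$. The free pairs of $B(M)$ together contribute at most $(1+k^{-4})^{k^2}\le2$. Writing $B(M,W)$ for the pairs of $B(M)$ that meet $W$, we obtain
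$$
\big|\mathbb E[\xi_MZ_{B(M)}\mid R,\Pi,x]\big|
\le2k^{-4(h-4r)}\;\mathbb E[Z_{B(M,W)}\mid R,\Pi,x].
$$

The set $W$ depends on $(R,\Pi,x)$. To remove this dependence, bound the right side by its sum over all $W\subseteq[k]$ with $|W|<4r$. There are at most $k^{4r}$ such sets, and every summand is nonnegative. For each fixed $W$, equation (3) gives $\mathbb EZ_{B(M,W)}=1$. Taking expectations and summing over $M$, we get the bound
$$
k^{2h}\cdot k^{4r}\cdot2k^{-4(h-4r)}=2k^{-2r}\le N^{-2}. \qquad∎
$$

### 4.4 The bad event

The function $\mathrm{Low}$ can be large, so it is not enough to show that the bad event is rare. We need the following stronger statement.

**Lemma 4.6.** $\ \mathbb E\big[\mathbf 1_{\rm bad}\cdot|\mathrm{Low}|\big]\le N^{-2}$.

*Proof.* Since $|\xi_M|\le1$, we have
$$
\mathbf 1_{\rm bad}\cdot|\mathrm{Low}|\le
\sum_{|M|<h}\ \sum_{|M'|=r}Z_{B(M)}\big(\mathbf 1[M'\text{ is shared}]+\mathbf 1[M'\text{ is biased}]\big).
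$$
Here $M$ and $M'$ range over matchings, and a matching is called shared or biased if all its pairs are. There are at most $k^{2h+2r}=k^{24r}$ choices of $(M,M')$. Fix one, and put $B=B(M)$.

*Shared matchings.* Fix $x$ and reveal the owners of the pairs in $K$ one at a time, with the pairs of $M'$ last. Suppose that $M'$ is shared, and consider a player who owns $i\ge1$ of its pairs. If this player also owns a pair of $K\setminus M'$, then all $i$ pairs repeat an owner seen earlier. Otherwise $i\ge2$, and $i-1\ge i/2$ of them do.

Thus at least $r/2$ pairs of $M'$ repeat an earlier owner. Each pair does so with conditional probability at most $k^2/t=k^{-52}$. The event that $M'$ is shared depends only on $(R,x)$, so (3) gives
$$
\mathbb E\big[Z_B\,\mathbf 1[M'\text{ is shared}]\big]=\Pr[M'\text{ is shared}]\le2^rk^{-26r}. \tag{5}
$$

*Biased matchings.* Suppose that $(R,\Pi)$ satisfies the conclusion of Lemma 3.2. Then at most $2ck^8$ vertex pairs $f$ have $|J(f)|>k^{-4}$.

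Reveal the disjoint pairs $x_e$, for $e\in M'$, one at a time. Each is uniform among at least $\binom{N-2r}2\ge N^2/4$ pairs. It is therefore biased with conditional probability at most $8ck^8/N^2=8k^{-52}$. Since $c\ge N$ and $r\ln k=O(\ln^2N)$,
$$
\Pr[M'\text{ is biased}]\le e^{-c}+(8k^{-52})^r\le2(8k^{-52})^r. \tag{6}
$$

Let $U\subseteq[k]$ be the set of endpoints of $M$ and $M'$, so $|U|\le24r$. Write $x_U=(x_a)_{a\in U}$ and $\Gamma=\mathbb E[Z_B\mid G,x_U]$. The event in (6) depends only on $(R,\Pi,x_U)$, and $x$ is independent of $(R,G,\Pi)$. Therefore
$$
\mathbb E\big[Z_B\,\mathbf 1[M'\text{ is biased}]\big]=\mathbb E\big[\Gamma\,\mathbf 1[M'\text{ is biased}]\big].
$$

We next bound $\mathbb E\Gamma^2$. Let $x'$ be a copy of $x$ that agrees with it on $U$ and is conditionally independent given $x_U$. Let $S$ be the set of vertices that appear in both tuples.

Every pair of $B$ meets one of the at most $2h$ endpoints of $M$. The images of $B$ under $x$ and $x'$ therefore have at most $2h|S|$ pairs in common. By (2),
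$$
\mathbb E_G\big[Z_B(x)Z_B(x')\big]\le(1-\theta)^{-2h|S|}\le2^{|S|}.
$$
Any $i$ specified vertices of $x$ outside $x_U$ all appear in $x'$ with probability at most $(k/N)^i$. Counting the subsets of $S$ gives
$$
\mathbb E\Gamma^2\le\mathbb E\,2^{|S|}\le2^{|U|}(1+k/N)^k\le2^{24r+1}.
$$
Together with (6), the Cauchy–Schwarz inequality yields
$$
\mathbb E\big[Z_B\,\mathbf 1[M'\text{ is biased}]\big]\le2^{14r}k^{-26r}. \tag{7}
$$

Summing (5) and (7) over all $(M,M')$ gives at most $k^{24r}\cdot2^{15r}k^{-26r}=(2^{15}/k^2)^r$. This is at most $N^{-2}$ for large $N$, because $k,r\ge\ln N$. ∎

We now combine the three estimates.

*Proof of Lemma 4.2.* Since $Z_K\ge0$, Lemma 4.3 gives
$$
\mathbb E[AZ_K]\ge\mathbb E[A\,\mathbf 1_{\rm good}Z_K]
=\mathbb E[A\,\mathrm{Low}]-\mathbb E[A\,\mathbf 1_{\rm bad}\,\mathrm{Low}]+\mathbb E[A\,\mathbf 1_{\rm good}\,\mathrm{High}].
$$
The tuple $x$ is independent of $(G,A)$, so the first term equals $\mathbb E[A\cdot\mathbb E_x\mathrm{Low}]$. Lemmas 4.4, 4.5, and 4.6 show that
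$$
\mathbb E[AZ_K]\ge\mathbb E[A\Lambda]-O(k^3N^{-3/2}).
$$
The same argument applies to $1-A$. Since $\mathbb EZ_K=\mathbb E\Lambda=1$, this gives the reverse inequality. The lemma follows from (4). ∎

*Proof of Theorem 4.1.* Let $\mathcal H_i$ be the result of applying $i$ plantings and $q-i$ thinnings to $G(N,\theta)$. These operations commute, and $\mathcal H_0=\mathcal N_q$ and $\mathcal H_q=\mathcal Y_q$.

For $i\in[q]$, consider the following protocol. The players publicly sample $i-1$ plantings and $q-i$ thinnings, apply them to their own pairs, and run the given protocol. For fixed public coins, this only replaces the input by a function of the input, so the leakage is still at most $c$.

On $\mathcal Y_1$ the given protocol receives a sample from $\mathcal H_i$, and on $\mathcal N_1$ it receives a sample from $\mathcal H_{i-1}$. Apply Lemma 4.2 and sum over $i$. ∎

Thus up to $N$ independent sets can be planted while changing the acceptance probability by only $O(k^3/\sqrt N)=o(1)$.

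## 5 Streaming Lower Bounds

We now prove the streaming results. We make no attempt to optimize the exponents.

**Theorem 5.1** (Gap coloring). *Let $n$ be sufficiently large, let $\alpha\ge1$, and let $q$ be an integer with*
$$
(\alpha\ln n)^{1000}\le q\le\frac n{\alpha\ln^3n}.
$$
*Every randomized $p$-pass, $s$-bit algorithm that distinguishes $\chi(G)\le q$ from $\chi(G)>\alpha q$ on random-order streams of $n$-vertex graphs satisfies*
$$
ps\ge\frac{nq}{(\alpha\ln n)^{1000}}.
$$

**Corollary 5.2** (Approximation). *There is an absolute constant $C$ such that, for all sufficiently large $n$ and all $\alpha\ge1$, every randomized $p$-pass, $s$-bit $\alpha$-approximation algorithm for the chromatic number satisfies $ps\ge n^2/(\alpha\ln n)^C$. This holds even on random-order streams.*

The hard graph is a disjoint union of planted graphs, each on slightly more than $\alpha q$ vertices. A streaming algorithm reveals little information about a typical one of them. We first show how to turn this into a bound on leakage.

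### 5.1 From information to leakage

**Lemma 5.3.** *Suppose that a $t$-player protocol writes at most $\ell$ bits, and that $I(G;\Pi\mid R)\le b$ when $G$ is drawn from a distribution $\mu$. For every $L>0$, there is a protocol that follows it except that a player may abort, such that:*

1. *its leakage is at most $tL+\ln(\ell+1)$;*
2. *it aborts with probability at most $t(b+1)/L$ when $G\sim\mu$.*

*Proof.* Fix the public coins, and let $b_R$ be the mutual information between $G$ and $\Pi$ for this value of $R$. Let $Q(u)$ be the probability under $\mu$ that the transcript begins with the string $u$.

For each bit of $u$, divide its probability given the speaker's input and the earlier bits by its probability under $Q$ given the earlier bits. Let $\rho_j(u)$ be the product of these ratios over the bits written by player $j$. Player $j$ can compute $\rho_j(u)$, and
$$
\Pr[u\mid G]=Q(u)\prod_j\rho_j(u).
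$$
In the new protocol, player $j$ writes an abort symbol in place of any bit that would make $\rho_j$ exceed $e^L$. A bit of $Q$-probability zero counts as such a bit.

Every new transcript is either a complete transcript $u$ or an incomplete one $u$ followed by the abort symbol. On every input, its probability is at most $e^{tL}Q(u)$. The strings of each length have total $Q$-probability at most one. Summing over the $\ell+1$ lengths proves the first claim.

For the second claim, run the original protocol on $G\sim\mu$ and follow the process $S_j=\ln\rho_j$. Given $G$ and the board, the expected increment of $S_j$ is either zero or a relative entropy. Hence $S_j$ is a submartingale starting at zero. The expected final values of $S_1,\ldots,S_t$ sum to $b_R$, so each is at most $b_R$. The process $e^{-S_j}$ is a supermartingale, since the reciprocal of each new ratio has conditional mean at most one.

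Stop $S_j$ when it first exceeds $L$ or when the protocol ends, and call its value $S^*$. Optional stopping gives $\mathbb ES^*\le b_R$ and $\mathbb Ee^{-S^*}\le1$. Since $\max(y,0)\le y+e^{-y}$ for all real $y$, Markov's inequality gives
$$
\Pr[S^*>L]\le(b_R+1)/L.
$$
Take a union bound over the players and average over $R$. ∎

### 5.2 The hard instances

Fix $n$, $\alpha$, and $q$ as in Theorem 5.1, and set
$$
N=\lceil\alpha q\ln^3n\rceil,\qquad k=\Big\lceil\frac{2N\ln n}q\Big\rceil,\qquad m=\lfloor n/N\rfloor .
$$
Then $q\le N\le n$ and $m\ge n/(2N)$. Moreover,
$$
2\ln^4n\le k\le3\alpha\ln^4n\le N^{1/200}. \tag{8}
$$
We may therefore use Section 4 with the parameters in (1).

**Lemma 5.4.** *With probability at least $1-1/n$, the disjoint union of $m$ samples from $\mathcal Y_q$ is $q$-colorable. With probability at least $1-1/n$, a sample from $\mathcal N_q$ has chromatic number greater than $\alpha q$.*

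*Proof.* A vertex lies in none of the $q$ planted sets of its sample with probability $(1-k/N)^q\le n^{-2}$. There are at most $n$ vertices, so all are covered with probability at least $1-1/n$. In that case, color each vertex by the index of a planted set that contains it.

The distribution $\mathcal N_q$ is $G(N,\theta')$ with
$$
\theta'\ge\theta(1-qk^2/N^2)\ge\theta/2\ge\frac1{100\ln n}.
$$
Put $a=\lfloor\ln^3n\rfloor$. The probability that there is an independent set of size $a$ is at most $\big(Ne^{-\theta'(a-1)/2}\big)^a\le1/n$. If there is none, the chromatic number exceeds $N/\ln^3n\ge\alpha q$. ∎

### 5.3 The reduction

*Proof of Theorem 5.1.* We may assume that $ps\le n^2$. Say that the algorithm accepts when it answers $\chi(G)\le q$.

We first turn the algorithm into a $t$-player protocol on $n$-vertex graphs. The public coins $R$ contain the owners, an independent uniform order on all vertex pairs, and the random string of the algorithm. In each pass, players $1,\ldots,t$ take turns. Each feeds its edges to the algorithm in the public order and writes the resulting memory state on the board. The last player finally writes the answer.

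By symmetry, the algorithm sees the edges in a uniformly random order. The protocol writes at most $\ell=2tps$ bits.

Run this protocol on the disjoint union of independent samples $G_1,\ldots,G_m$ from $\mathcal Y_q$, padded with isolated vertices. Let $D_i$ be the list of sets planted in $G_i$. Write $D$ for all these lists, and $D_{-i}$ for all except $D_i$. The graphs $G_i$ are independent given $(R,D)$, so
$$
\sum_{i=1}^mI(G_i;\Pi\mid R,D)\le I(G_1,\ldots,G_m;\Pi\mid R,D)\le\ell .
$$
Choose $i$ whose summand is at most $\ell/m$. The entropy of $D_i$ is at most $qk\ln N$. The chain rule gives
$$
I(G_i;\Pi\mid R,D_{-i})\le b:=\frac\ell m+qk\ln N. \tag{9}
$$

We next obtain a protocol for one $N$-vertex graph. The players place their input in position $i$ and sample $D_{-i}$ publicly. Given $D_{-i}$, the edges of the other graphs are independent, so each player can privately sample the pairs that it owns in them. They then run the protocol above.

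By Lemma 5.4, this protocol accepts $\mathcal Y_q$ with probability at least $2/3-1/n$. It accepts $\mathcal N_q$ with probability at most $1/3+1/n$. Its information cost on $\mathcal Y_q$ is bounded by (9).

Apply Lemma 5.3 with $\mu=\mathcal Y_q$ and $L=10t(b+1)$, and reject whenever a player aborts. The acceptance probability on $\mathcal Y_q$ falls by at most $1/10$, and that on $\mathcal N_q$ does not rise. The two probabilities still differ by more than $1/5$. Since $q\le N$, Theorem 4.1 shows that the leakage cannot be at most $c$. Hence
$$
10k^{108}\Big(\frac\ell m+qk\ln N+1\Big)+\ln(\ell+1)>\frac{N^2}{k^{60}} .
$$

By (8) and $ps\le n^2$, both $\ln N$ and $\ln(\ell+1)$ are at most $k$. The terms on the left other than $10k^{108}\ell/m$ therefore sum to at most $k^{111}N\le N^2/(2k^{60})$. It follows that $\ell>mN^2/(20k^{168})$. Finally,
$$
ps=\frac\ell{2k^{54}}>\frac{nN}{80k^{222}}\ge\frac{nq}{80\,(3\alpha\ln^4n)^{222}}\ge\frac{nq}{(\alpha\ln n)^{1000}}
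$$
for all sufficiently large $n$. ∎

*Proof of Corollary 5.2.* An $\alpha$-approximation distinguishes $\chi(G)\le q$ from $\chi(G)>\alpha q$. Take $q=\lfloor n/(\alpha\ln^3n)\rfloor$.

If $q\ge(\alpha\ln n)^{1000}$, Theorem 5.1 gives $ps\ge n^2/(\alpha\ln n)^{1004}$. Otherwise $n\le(\alpha\ln n)^{1004}$, and so $ps\ge1\ge n^2/(\alpha\ln n)^{2008}$. ∎

The proof of Lemma 5.4 bounds the chromatic number from below only through the independence number. Both results therefore hold for the fractional chromatic number as well.

## 6 Conclusion and Open Questions

We have shown that approximating the chromatic number within any polylogarithmic factor requires the product of space and passes to be nearly quadratic. Three questions remain.

- What is the right dependence on $\alpha$? Our exponent is large, while $\widetilde O(n^2/\alpha^2)$ bits suffice in one pass to distinguish $q$ colors from $\alpha q$ colors [ASY26].
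- What happens for a constant number of colors? Theorem 5.1 needs $q$ to be at least polylogarithmic. It does not rule out a multi-pass semi-streaming algorithm that colors $3$-colorable graphs with $O(1)$ colors.
- Does a similar bound hold in the CONGEST model, as expected in [ACKP21]? Our players share all the vertices, so the proof does not provide the small cut that the usual reduction needs.
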